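\documentclass[a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\SO}{\mathcal{O}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\GWs}{\mathcal{GW}}
\newcommand{\LG}{\mathrm{LG}}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\Coh}{\mathrm{Coh}}
\DeclareMathOperator{\Sing}{Sing}
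\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Rees}{Rees}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\colim}{colim}

\title{Hermitian $K$-theory via moduli of Gorenstein Calabi--Yau schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Hermitian $K$-theory, in each of its four shifts, is a stable moduli space of projective Gorenstein schemes with trivialized dualizing sheaf. Over a regular base on which two is invertible, Serre duality identifies the group completion of the groupoid of such schemes of dimension $d$ with the Grothendieck--Witt space $\GWs^{[-d]}$, up to $\A^1$-homotopy. In dimension three the stable moduli space is the infinite Lagrangian Grassmannian. Over a field we also determine the deformation classes, without group completion. In particular, any two Calabi--Yau threefolds are joined by a chain of flat families of Gorenstein schemes with trivial dualizing sheaf. The case $d=0$ is due to Hoyois, Jelisiejew, Nardin and Yakerson. The passage to positive dimension rests on a moving theorem which removes the choice of a polarization.
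\end{abstract}

\maketitle

\section{Introduction}

Serre duality is the basic geometric source of symmetric forms. A projective morphism with trivial relative dualizing sheaf produces a class in the Hermitian $K$-theory of its target, and the source only has to be Gorenstein. This freedom is useful even for questions about smooth varieties. Huang and Xie \cite{HX} computed the Hermitian $K$-theory of Lagrangian Grassmannians, and their basis is obtained by pushing forward from reducible Gorenstein schemes. It is then natural to ask how much of Hermitian $K$-theory is visible through Gorenstein models. Do they give all classes, and do their deformations give all relations? For finite morphisms, and hence for the unshifted theory, Hoyois, Jelisiejew, Nardin and Yakerson \cite{HJNY} proved that the answer is yes.

In this paper, we answer the question in every dimension, for all shifts and all higher Grothendieck--Witt groups. Let us introduce the objects. An \emph{oriented Gorenstein $d$-fold} over a scheme $S$ is a flat projective morphism $p:Z\to S$, whose fibers are Gorenstein of pure dimension $d$ or empty, together with an isomorphism $\SO_Z\cong\omega_{Z/S}$. These are the Calabi--Yau schemes of the title. They may be reducible or non-reduced, and no polarization is chosen. They form a groupoid $\G_d(S)$, which is a commutative monoid under disjoint union. The pairing
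\[
Rp_*\SO_Z\otimes Rp_*\SO_Z\longrightarrow Rp_*\SO_Z\cong Rp_*\omega_{Z/S}\xrightarrow{\ \mathrm{tr}\ }\SO_S[-d]
\]
is symmetric and non-degenerate. It therefore defines a map
\[
\sigma_d:\G_d(S)^{\gp}\longrightarrow\GWs^{[-d]}(S)
\]
from the group completion to the Grothendieck--Witt space of perfect complexes with duality in $\SO_S[-d]$. Write $\Delta^\bullet$ for the cosimplicial scheme of algebraic simplices.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:intro-main}
Let $S$ be a regular Noetherian affine scheme of finite Krull dimension with $\frac12\in\SO_S$, and let $d\geq0$. Then $\sigma_d$ induces an equivalence of infinite loop spaces
\[
\big|\G_d(S\times\Delta^\bullet)\big|^{\gp}\xrightarrow{\ \simeq\ }\GWs^{[-d]}(S).
\]
\end{theorem}

On connected components, this says that $\GW_0^{[-d]}(S)$ is the group generated by oriented Gorenstein $d$-folds over $S$, subject only to disjoint union and deformation over $S\times\A^1$. Over a field, the group completion can be removed from this statement. Call two oriented Gorenstein $d$-folds over a field $F$ \emph{deformation equivalent} if they are joined by a finite chain of oriented Gorenstein $d$-folds over $\A^1_F$.

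\begin{theorem}[Theorem \ref{thm:field}]\label{thm:intro-field}
Let $F$ be a field of characteristic different from two, and let $d\geq1$. Then $\sigma_d$ is a bijection from the set of deformation classes of non-empty oriented Gorenstein $d$-folds over $F$ to $\GW^{[-d]}_0(F)$. Explicitly, the following is a complete set of invariants of such a scheme $Z$.
\begin{enumerate}[leftmargin=25pt,label={\rm(\alph*)}]
\item If $d\equiv0\pmod 4$: the integer $\chi(Z,\SO_Z)$ and the Witt class of the form on $H^{d/2}(Z,\SO_Z)$.
\item If $d\equiv1\pmod 4$: the parity of $\sum_{i<d/2}h^i(Z,\SO_Z)$.
\item If $d\equiv2\pmod 4$: the integer $\chi(Z,\SO_Z)$.
\item If $d\equiv3\pmod 4$: none; all such schemes are deformation equivalent.
\end{enumerate}
\end{theorem}

The case $d=0$ of Theorem \ref{thm:intro-main} is the main theorem of \cite{HJNY}, which holds there over any ring. The idea of \emph{loc.\ cit.}\ is to degenerate a finite Gorenstein algebra to one of the form $\SO\oplus E\oplus\SO$, which remembers only a symmetric form. The degenerations of Section \ref{sec:geometry} are theirs, carried out over a Cohen--Macaulay scheme of dimension $d$.

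For $d>0$ a new difficulty appears. Such a degeneration needs a finite map from $Z$ to a fixed scheme. A finite map to $\PP^d_S$ need not exist, even for $S$ affine \cite{GLL}. When it exists, it remembers a polarization, and hence a Hilbert polynomial, which $\GWs^{[-d]}$ does not see. We deal with this in three steps. In Section \ref{sec:supports} we show that oriented Gorenstein $d$-folds finite over a product $Y$ of projective spaces model the Hermitian $K$-theory of $Y$ with $d$-dimensional supports. In Section \ref{sec:moving} we prove a \emph{moving theorem}: stably, a map which is finite to the product can be made finite to every factor. In Section \ref{sec:main} we resolve $\G_d$ by schemes carrying several polarizations, and the first two steps turn this resolution into one that has an evident contraction. Moving inside a cone by means of finite covers is an idea that goes back to Lawson \cite{Law} and Friedlander--Lawson \cite{FL}. Here the covers have to be oriented, and we give explicit equations for them over $\Z[\frac12]$.

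\subsection{Some consequences}

\subsubsection{The Lagrangian Grassmannian as a moduli space}
Schlichting and Tripathi \cite[\S8]{ST} proved that, over a regular base with $\frac12$, the space $\GWs^{[n]}$ is motivically equivalent to $\Z\times\mathrm{GrO}$, $\mathrm{Sp}/\mathrm{GL}$, $\Z\times\mathrm{BSp}$, $\mathrm{O}/\mathrm{GL}$ for $n\equiv0,1,2,3\pmod4$. Moreover, $\mathrm{Sp}_{2n}/\mathrm{GL}_n$ is an affine bundle over the Lagrangian Grassmannian $\LG(n)$. Theorem \ref{thm:intro-main} thus gives motivic equivalences
\[
\G_1^{\gp}\simeq\mathrm{O}/\mathrm{GL},\qquad
\G_2^{\gp}\simeq\Z\times\mathrm{BSp},\qquad
\G_3^{\gp}\simeq\colim_n\LG(n),\qquad
\G_4^{\gp}\simeq\Z\times\mathrm{GrO},
\]
and the pattern repeats with period four. This is in the spirit of the Madsen--Weiss theorem \cite{MW}. In particular, the varieties studied in \cite{HX} through Gorenstein models are themselves the finite approximations to the stable moduli space of Gorenstein Calabi--Yau threefolds.

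\subsubsection{Connectedness of Calabi--Yau threefolds}
Reid \cite{Rei} asked whether Calabi--Yau threefolds form a single web under degeneration and resolution. By Theorem \ref{thm:intro-field}(d), flat deformations alone connect all smooth projective threefolds with trivial canonical bundle, once all Gorenstein degenerations are allowed. Our intermediate schemes are in general non-reduced and may be disconnected, so this does not settle Reid's question. Non-reduced degenerations of particular Calabi--Yau varieties have been studied before, for example in \cite{BE,BM}. The invariant in (b) generalizes Mumford's parity of a theta characteristic \cite{Mum}; the content of the theorem is that there are no further invariants.

\subsubsection{Gorenstein singularities are necessary}
In a flat projective family of local complete intersection threefolds, the degree of the third Chern class of the virtual tangent bundle is constant. It equals $-200$ for a smooth quintic and $0$ for an abelian threefold. Both theorems therefore fail if ``Gorenstein'' is replaced by ``smooth'' or by ``local complete intersection''.

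\subsection*{Convention}
We fix a regular Noetherian ring $k$ of finite Krull dimension with $\frac12\in k$. All schemes are quasi-projective over $k$. A \emph{presheaf} is a presheaf of spaces on smooth affine $k$-schemes. We put $(\Sing F)(S)=|F(S\times\Delta^\bullet)|$, and call a map an \emph{$\A^1$-equivalence} if $\Sing$ turns it into an objectwise equivalence. The functor $\Sing$ commutes with colimits, finite products and group completion. The $\A^1$-equivalences form the strongly saturated class generated by the projections $U\times\A^1\to U$, cf.\ \cite[\S2.3]{MV}.

Two objects over $S$ are \emph{homotopic}, written $\sim$, if they are joined by a chain of objects over $S\times\A^1$, using the fibers at $0$ and $1$. A homotopy is \emph{natural} if it is functorial and compatible with base change. Naturally homotopic maps of presheaves become homotopic after applying $\Sing$.

We use the Grothendieck--Witt space of a Poincar\'e $\infty$-category \cite{CDH1,CDH2}. Since two is invertible, a Poincar\'e structure is determined by its duality, and $\GWs^{[n]}$ agrees with the space of Schlichting \cite{Sch17}, cf.\ \cite[Appendix B]{CDH2}. It is $\A^1$-invariant on regular schemes \cite[Theorem 9.8]{Sch17}.

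\section{Geometry of oriented Gorenstein schemes}\label{sec:geometry}

Fix $d\geq0$.

\subsection{Cohen--Macaulay sheaves}
Let $Y$ be a product of projective spaces over $k$, of relative dimension $n\geq d$. Put $c=n-d$ and $Y_S=Y\times S$. Let $\Coh_d(Y_S)$ be the category of coherent sheaves whose support has fibers of dimension at most $d$ over $S$. Let $\E(Y_S)\subset\Coh_d(Y_S)$ consist of the sheaves that are flat over $S$ and whose fibers are zero or Cohen--Macaulay of pure dimension $d$.

\begin{lemma}\label{lem:cm}
A sheaf $E\in\Coh_d(Y_S)$ lies in $\E(Y_S)$ if and only if it locally has a finite free resolution of length at most $c$. In this case $\mathcal{E}xt^j(E,\omega_{Y_S/S})=0$ for $j\neq c$. The functor $E^\sharp=\mathcal{E}xt^c(E,\omega_{Y_S/S})$ is an exact duality on $\E(Y_S)$ which commutes with base change.
\end{lemma}

\begin{proof}
If $E\in\E(Y_S)$, its fibers have local projective dimension at most $c$ by the Auslander--Buchsbaum formula. By flatness, so does $E$.

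Conversely, let $P$ be a complex of finite free modules in degrees $[-c,0]$ on an open subset of $Y_S$. Suppose that $P$ is exact outside a closed set with fibers of dimension at most $d$. On each fiber, $P$ is exact in codimension less than $c$. By the acyclicity lemma \cite[\S1.4]{BH}, it resolves there a module which is zero or Cohen--Macaulay of pure codimension $c$. By the local criterion for flatness, $P$ resolves an $S$-flat sheaf with these fibers. The complex $P^\vee[c]$ and all base changes of $P$ satisfy the same hypotheses. The result follows.
\end{proof}

In particular, $\E(Y_S)$ is closed under extensions and under kernels of surjections. A subobject is \emph{admissible} if the quotient lies in $\E(Y_S)$.

A \emph{Cohen--Macaulay $d$-fold} over $S$ is a flat projective morphism $B\to S$ whose fibers are empty or Cohen--Macaulay of pure dimension $d$. Write $\omega_B=\omega_{B/S}$. Let $\E(B)$ be the category of coherent $\SO_B$-modules that are flat over $S$ with maximal Cohen--Macaulay (possibly zero) fibers. If $B\subset Y_S$, then $\E(B)$ consists of the objects of $\E(Y_S)$ killed by the ideal of $B$, and Grothendieck duality gives $E^\sharp=\mathcal{H}om_B(E,\omega_B)$. So $\E(B)$ is an exact category with duality, and pushforward along a finite map of Cohen--Macaulay $d$-folds preserves the duality.

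A \emph{symmetric $B$-space} is an object $E\in\E(B)$ with a non-degenerate symmetric form $\beta:E\otimes_B E\to\omega_B$. We write $H(V)=V\oplus V^\sharp$ for the hyperbolic space. A \emph{sublagrangian} is an admissible subobject $L\subset E$ with $L\subset L^\perp$.

\subsection{The Rees construction}
Let $(E_i)_{i\in\Z}$ be a finite increasing filtration of $E$ by admissible subobjects, in $\E(B)$ or in $\E(Y_S)$. Put
\[
\Rees(E)=\sum_i t^iE_i[t]\subset E[t,t^{-1}].
\]

\begin{lemma}\label{lem:rees}
The sheaf $\Rees(E)$ is a natural homotopy of filtered objects between $E$, at $t=1$, and $\gr E$, at $t=0$. If $E$ is a symmetric space and $E_i^\perp=E_{-1-i}$ for all $i$, then it is a homotopy of symmetric spaces. In particular, $E\sim(L^\perp/L)\perp H(L)$ for every sublagrangian $L\subset E$.
\end{lemma}

\begin{proof}
The subsheaves $\Rees(E_i)$ filter $\Rees(E)$ with graded pieces $t^i(\gr_iE)[t]$. So $\Rees(E)$ is a filtered object of the corresponding category over $S\times\A^1$, and its fibers are as stated. In the symmetric case, $\beta(E_i,E_j)=0$ for $i+j<0$. Hence the $t$-linear extension of $\beta$ takes polynomial values on $\Rees(E)$. It pairs the graded pieces of index $i$ and $-i$ perfectly, and is therefore non-degenerate. For the last claim, take $E_{-1}=L$, $E_0=L^\perp$ and $E_1=E$.
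\end{proof}

\subsection{Oriented algebras}

\begin{definition}
An \emph{oriented $B$-algebra} is a commutative $\SO_B$-algebra $A\in\E(B)$ with an $\SO_B$-linear map $\tau:A\to\omega_B$ such that the form $(x,y)\mapsto\tau(xy)$ is non-degenerate.
\end{definition}

For $Z=\Spec_BA$, the sheaf $\omega_{Z/S}$ corresponds to $\mathcal{H}om_B(A,\omega_B)$. So an oriented $B$-algebra is the same as an oriented Gorenstein $d$-fold over $S$ with a finite $S$-morphism to $B$. Products of algebras correspond to disjoint unions. We use the same letter for an oriented algebra and for its underlying symmetric space.

Conversely, a symmetric $B$-space $(E,\beta)$ defines an oriented $B$-algebra
\[
a(E)=a_B(E)=\SO_B\oplus E\oplus\omega_B,
\]
with $\tau(b,e,w)=w$ and
\[
(b,e,w)\cdot(b',e',w')=\big(bb',\ be'+b'e,\ bw'+b'w+\beta(e,e')\big).
\]
Its underlying symmetric space is $E\perp H(\SO_B)$.

\begin{lemma}\label{lem:isotropic}
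Let $R$ be an oriented $B$-algebra. Suppose that the unit $\SO_B\to R$ is injective with admissible image $L$, and that $\tau(1)=0$. Then $R$ is naturally homotopic to $a(L^\perp/L)$.
\end{lemma}

\begin{proof}
The subobject $L$ is a sublagrangian with $L^\perp=\ker\tau$, and $\tau$ identifies $R/L^\perp$ with $L^\sharp=\omega_B$. Consider
\[
\widetilde R=L[t]+tL^\perp[t]+t^2R[t]\subset R[t],\qquad\widetilde\tau=t^{-2}\tau.
\]
It is a subalgebra, since it contains $t^2R[t]$. As a symmetric space it is isometric, by multiplication with $t^{-1}$, to the Rees space of Lemma \ref{lem:rees}. So it is an oriented algebra over $B\times\A^1$. Its fiber at $1$ is $R$. Its fiber at $0$ is the graded algebra $\SO_B\oplus L^\perp/L\oplus\omega_B$, in which the product of two elements of degree one is given by the induced form. This is $a(L^\perp/L)$.
\end{proof}

\begin{lemma}\label{lem:stabilize}
For every oriented $B$-algebra $A$, the algebra $A\times a(0)$ is naturally homotopic to $a(A)$.
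\end{lemma}

\begin{proof}
Write the elements of $R=A\times a(0)$ as $(x,b,w)\in A\oplus\SO_B\oplus\omega_B$. For $s\in\A^1$, put
\[
\tau_s(x,b,w)=\tau(x)+w-s\,b\,\tau(1).
\]
On the factor $a(0)$ the associated form is $bw'+b'w-s\,bb'\tau(1)$, which is non-degenerate for all $s$. So $\tau_s$ is a homotopy from the product orientation $\tau_0$ to $\tau_1$.

The unit $(1,1,0)$ of $R$ spans a direct summand $L\cong\SO_B$, and $\tau_1(1,1,0)=0$. The kernel of $\tau_1$ is the direct sum of $L$ and the image of the map $x\mapsto(x,0,-\tau(x))$. This map is an isometry onto its image, because $\omega_B$ has square zero in $a(0)$. Thus $L^\perp/L\cong A$, and Lemma \ref{lem:isotropic} applies.
\end{proof}

In the group completion of the monoid of homotopy classes of oriented $B$-algebras, put
\[
\gamma_B(E)=[a(E)]-[a(0)].
\]

\begin{corollary}\label{cor:gamma}
The class $\gamma_B(E)$ depends only on the homotopy class of $E$, and it is additive in $E$. Moreover, $\gamma_B(A)=[A]$ for every oriented $B$-algebra $A$.
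\end{corollary}

\begin{proof}
The first claim is clear, and the last one is Lemma \ref{lem:stabilize}. Taking $A=a(E)$ gives
\[
\gamma_B(E\perp H(\SO_B))=\gamma_B(E)+[a(0)].
\]
Taking $A=a(E)\times a(E')$, and using this formula twice, gives
\[
\gamma_B(E\perp E')+2[a(0)]=[a(E)]+[a(E')].
\]
This is additivity.
\end{proof}

Now let $B$ be a Cohen--Macaulay $d$-fold over a smooth affine $k$-scheme $T$. For $S\to T$, let $\G(B_S)$ be the groupoid of oriented $B_S$-algebras and $\Q(B_S)$ that of symmetric $B_S$-spaces. As $S$ varies, we get presheaves $\G_B$ and $\Q_B$ on the category of smooth affine $k$-schemes with a map to $T$.

\begin{proposition}\label{prop:fixed-B}
The forgetful map $\G_B^{\gp}\to\Q_B^{\gp}$ is an $\A^1$-equivalence.
\end{proposition}

\begin{proof}
Fix $S\to T$. Let $u:M\to M'$ be the forgetful map from $M=\Sing\G_B(S)$ to $M'=\Sing\Q_B(S)$. It is a map of commutative monoids. Put $z=a(0)$ and $h=u(z)$. The construction $a$ gives a map of spaces $a:M'\to M$. The composite $ua$ is addition of $h$, and $au$ is homotopic to addition of $z$ by Lemma \ref{lem:stabilize}.

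It follows that the ring map $H_*(M)[z^{-1}]\to H_*(M')[h^{-1}]$ is bijective. Indeed, $yh=u_*a_*(y)$ gives surjectivity, and $u_*(xz^j)=0$ implies $xz^{j+1}=0$. In the same way, $u$ is bijective on $\pi_0$ after inverting $z$ and $h$. Now invert the remaining elements of $\pi_0$. By the group completion theorem \cite{McS}, the map $u^{\gp}$ is a homology equivalence. It is a map of infinite loop spaces, hence an equivalence.
\end{proof}

\section{Hermitian $K$-theory with supports}\label{sec:supports}

In this section $S$ is a smooth affine $k$-scheme, and all functors on complexes are derived.

\subsection{Construction of the maps}
Let $Y$ be a product of projective spaces of relative dimension $n$; we allow $Y=\Spec k$. Let $q:Y_S\to S$ be the projection. Denote by $\D(Y_S)$ the $\infty$-category of perfect complexes on $Y_S$ whose support has fibers of dimension at most $d$ over $S$. We give it the Poincar\'e structure
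\[
M\longmapsto\hom_S\big(q_*(M\otimes M),\SO_S[-d]\big)^{hC_2}.
\]
By Grothendieck duality, the associated duality has values in $\omega_{Y_S/S}[n-d]$. Put
\[
\F(Y)(S)=\GWs\big(\D(Y_S)\big).
\]
Thus $\F(\Spec k)=\GWs^{[-d]}$.

For any morphism $g:Y\to Y'$, the functor $g_*$ preserves perfect complexes and the support condition. Its lax monoidal structure carries forms to forms, and Grothendieck duality says that it is then a Poincar\'e functor, cf.\ \cite[\S5.1]{CHN}. It commutes with base change in $S$, since $Y$ and $Y'$ are flat over $k$. So $\F(Y)$ is a presheaf of infinite loop spaces, covariant in $Y$.

Let $\G(Y)(S)$ be the groupoid of pairs $(Z,f)$, where $Z\in\G_d(S)$ and $f:Z\to Y_S$ is an $S$-morphism. The orientation of $p:Z\to S$ gives a trace $p_*\SO_Z\to\SO_S[-d]$. This trace commutes with base change \cite[Theorem 3.6.5]{Con}. No higher coherence is involved here, because the space of maps $p_*\SO_Z\to\SO_S[-d]$ is discrete. Multiplication followed by the trace makes $f_*\SO_Z$ a Poincar\'e object of $\D(Y_S)$. We obtain maps
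\[
\sigma_Y:\G(Y)^{\gp}\longrightarrow\F(Y),
\]
compatible with all morphisms $Y\to Y'$. For $Y=\Spec k$ this is $\sigma_d$. Let $\G^{\fin}(Y)\subset\G(Y)$ be the subpresheaf on which $f$ is finite.

\begin{theorem}\label{thm:linear}
If $n\geq d$, then $\sigma_Y:\G^{\fin}(Y)^{\gp}\to\F(Y)$ is an $\A^1$-equivalence.
\end{theorem}

We prove this after two lemmas.

\subsection{Cohen--Macaulay envelopes}

\begin{lemma}\label{lem:envelope}
Let $n\geq d$, and let $C\subset Y_S$ be a closed subscheme with fibers of dimension at most $d$. Then $C$ is a closed subscheme of a Cohen--Macaulay $d$-fold $B\subset Y_S$.
\end{lemma}

\begin{proof}
We use the avoidance lemma of Gabber, Liu and Lorenzini \cite[Theorem 5.1]{GLL}, in the following form. Let $X$ be projective over a Noetherian affine scheme. Let $C\subset X$ be a closed subscheme containing no positive-dimensional irreducible component of any fiber. Then there is a section of some $\SO_X(m)$ whose zero scheme contains $C$ and has the same property.

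Suppose that $C\subset X\subset Y_S$, where $X$ is a Cohen--Macaulay $e$-fold with $e>d$. The section just described is a non-zero-divisor on every fiber of $X$. Its zero scheme is therefore flat over $S$, and it is a Cohen--Macaulay $(e-1)$-fold containing $C$. Start with $X=Y_S$ and repeat.
\end{proof}

\begin{lemma}\label{lem:derived}
If $n\geq d$, the inclusion induces an equivalence $D^b(\E(Y_S))\simeq\D(Y_S)$ which preserves the duality.
\end{lemma}

\begin{proof}
The scheme $Y_S$ is regular, so all bounded coherent complexes are perfect. By the Artin--Rees lemma, $D^b(\Coh_d(Y_S))\to\D(Y_S)$ is an equivalence, cf.\ \cite[1.15]{Kel}.

By Lemma \ref{lem:envelope}, every sheaf in $\Coh_d(Y_S)$ is a module over some Cohen--Macaulay $d$-fold $B\subset Y_S$. It is then a quotient of a sum of sheaves $\SO_B(-m)$, which lie in $\E(Y_S)$. If the sheaf has local projective dimension at most $e$, the kernel of this surjection has local projective dimension at most $\max(c,e-1)$. By Lemma \ref{lem:cm}, every object of $\Coh_d(Y_S)$ thus has a finite resolution in $\E(Y_S)$. Since $\E(Y_S)$ is closed under extensions and kernels of surjections, $D^b(\E(Y_S))\to D^b(\Coh_d(Y_S))$ is an equivalence. Finally, the duality of $\D(Y_S)$ restricts to $\sharp$ on $\E(Y_S)$ by Lemma \ref{lem:cm}.
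\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Let $\Q(Y)(S)$ be the groupoid of symmetric spaces in $\E(Y_S)$. The map $\sigma_Y$ factors as
\[
\G^{\fin}(Y)^{\gp}\xrightarrow{\ (1)\ }\Q(Y)^{\gp}\xrightarrow{\ (2)\ }\GWs\big(\E(Y_{-})\big)\xrightarrow{\ (3)\ }\F(Y).
\]
The Grothendieck--Witt space of an exact category with duality agrees with that of its bounded derived $\infty$-category, by the main result of \cite{MS}. So (3) is an objectwise equivalence by Lemma \ref{lem:derived}. The map (2) is an $\A^1$-equivalence by Proposition \ref{prop:split}. It remains to treat (1).

Let $\mathcal B(S)$ be the poset of Cohen--Macaulay $d$-folds $B\subset Y_S$. By Lemma \ref{lem:envelope}, it is filtered, every finite map $Z\to Y_S$ with $Z\in\G_d(S)$ factors through one of its members, and every object of $\E(Y_S)$ is a module over one of its members. Hence
\begin{equation}\label{eq:filtered}
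\G^{\fin}(Y)(S)^{\gp}=\colim_{B\in\mathcal B(S)}\G(B)^{\gp},\qquad
\Q(Y)(S)^{\gp}=\colim_{B\in\mathcal B(S)}\Q(B)^{\gp}.
\end{equation}
Since the indexing poset depends on $S$, we rewrite these colimits.

Let $\mathcal I$ be the category of pairs $(T,B)$, with $T$ smooth affine and $B\in\mathcal B(T)$. A morphism $(T,B)\to(T',B')$ is a map $g:T\to T'$ with $B\subset g^*B'$. For a presheaf $P$ on schemes over $T$, put
\[
(T_\sharp P)(S)=\coprod_{g:S\to T}P(S,g).
\]
The functor $T_\sharp$ preserves colimits and sends the projections $U\times\A^1\to U$ to such projections. It therefore preserves $\A^1$-equivalences. By Proposition \ref{prop:fixed-B}, the map
\begin{equation}\label{eq:colim-I}
\colim_{(T,B)\in\mathcal I}T_\sharp\big(\G_B^{\gp}\big)\longrightarrow\colim_{(T,B)\in\mathcal I}T_\sharp\big(\Q_B^{\gp}\big)
\end{equation}
is an $\A^1$-equivalence.

There is an evident map from \eqref{eq:colim-I} to (1), and we claim that it is an objectwise equivalence on source and target. On $S$, the two sides of \eqref{eq:colim-I} are the colimits of $\G(g^*B)^{\gp}$ and $\Q(g^*B)^{\gp}$ over the category of triples $(T,B,g:S\to T)$. The functor $(T,B,g)\mapsto g^*B$ to $\mathcal B(S)$ has the left adjoint $B_0\mapsto(S,B_0,\mathrm{id})$, so it is cofinal. The claim now follows from \eqref{eq:filtered}.
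\end{proof}

\section{On the moving theorem}\label{sec:moving}

Fix $r\geq0$, and put $Y_N=(\PP^N)^{r+1}$. Let $\G^{\st}(Y_N)\subset\G^{\fin}(Y_N)$ be the subpresheaf of \emph{strongly finite} pairs $(Z,f)$, that is, those for which every component $f_j:Z\to\PP^N_S$ is finite. We let $N$ grow along the standard linear embeddings. The aim of this section is to prove the following result.

\begin{theorem}\label{thm:moving}
The map $\colim_N\G^{\st}(Y_N)^{\gp}\to\colim_N\G^{\fin}(Y_N)^{\gp}$ is an $\A^1$-equivalence.
\end{theorem}

\subsection{Oriented covers}
Fix $N$ and write $Y=Y_N$. Let $Y\subset\PP^m$ be the Segre embedding, with coordinates $x_0,\dots,x_m$, and put $L=\SO_{\PP^m}(1)|_Y$.

Let $P$ be a $k$-scheme. A \emph{cover with values in $P$} is an oriented Gorenstein $0$-fold $\Gamma\to Y$ together with a morphism $\nu:\Gamma\to P$. In particular, $\Gamma\to Y$ is finite locally free. Let $C(Y,P)$ be the group completion of the monoid of homotopy classes of such covers. It is covariant in $P$. The fiber product over $Y$ defines a bilinear map
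\[
C(Y,P)\times C(Y,P')\longrightarrow C(Y,P\times P').
\]
For $o\in P(k)$, let $[o]$ be the class of the cover $\Gamma=Y$, with the standard orientation and the constant map to $o$.

Let $o=(1:0:\dots:0)\in\PP^{m+1}$, and let $\rho:\PP^{m+1}\smallsetminus\{o\}\to\PP^m$ be the projection from $o$.

\begin{lemma}\label{lem:cone}
Let $0\leq i\leq m$. In $C(Y,\PP^{m+1})$, the class $[o]$ is an integral linear combination of covers $(\Gamma,\nu)$ with the following properties.
\begin{enumerate}[leftmargin=25pt,label={\rm(\alph*)}]
\item Outside $\nu^{-1}(o)$, the map $\rho\nu$ is the structure map $\Gamma\to Y\subset\PP^m$.
\item The section $x_i$ vanishes at every point of $\nu^{-1}(o)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T=\mathrm{Proj}_Y\mathrm{Sym}(\SO\oplus L)$. This $\PP^1$-bundle over $Y$ has homogeneous fiber coordinates
\[
v\in H^0(T,\SO_T(1)),\qquad u\in H^0(T,\SO_T(1)\otimes L^{-1}).
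\]
The divisors $D_0=\{u=0\}$ and $D_\infty=\{v=0\}$ are disjoint sections. Put $D=D_0+D_\infty$. We identify $\omega_{T/Y}$ with $\SO(-D)$ by means of the relative logarithmic form $d\log(u/v)$, which has residue $1$ along $D_0$. Define
\[
\nu=(v:ux_0:\dots:ux_m):T\longrightarrow\PP^{m+1}.
\]
Then $\nu^{-1}(o)=D_0$, and every cover mapping to $T$ over $Y$ satisfies (a).

Put $M=\SO_T(m+1)\otimes L$, and consider the sections
\[
g=x_iv^{m+1}+\sum_{l=0}^{m}x_l^{\,l+2}u^{l+1}v^{m-l},\qquad
f=uvg^2+t\,x_iv^{2m+4}
\]
of $M$ on $T$ and of $M^{2}(D)$ on $T\times\A^1$, respectively. The coefficients of the binary form $g$ have no common zero on $Y$. So $G=\{g=0\}$ is finite locally free over $Y$. Over any point of $Y$, the form $uvg^2$ is non-zero and divisible by $u$, so it is not a multiple of $v^{2m+4}$. Hence $B=\{f=0\}$ is finite locally free over $Y\times\A^1$. By adjunction,
\[
\omega_{B/Y\times\A^1}=M^{2}|_B .
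\]
Thus $M|_B$ is a symmetric $B$-space, in the sense of Section \ref{sec:geometry} with $d=0$. The algebras $a_B(M|_B)$ and $a_B(0)$ are homotopies of covers, and therefore
\begin{equation}\label{eq:move1}
\gamma_{B_0}(M|_{B_0})=\gamma_{B_1}(M|_{B_1})\quad\text{in }C(Y,\PP^{m+1}).
\end{equation}

We compute the left-hand side. We have $B_0=D+2G$ and $M=\SO(G)$, so
\[
M|_{B_0}=\SO(G)/\SO(-D-G),\qquad\omega_{B_0}=\SO(2G)/\SO(-D).
\]
The form is induced by multiplication. The submodule
\[
\Lambda=\SO(-D)/\SO(-D-G)
\]
is an invertible $\SO_G$-module. It is admissible, since the quotient is invertible on the finite locally free $Y$-scheme $D+G$. It is a sublagrangian with $\Lambda^\perp=\SO/\SO(-D-G)$. Hence $\Lambda^\perp/\Lambda=\SO_D$ is the symmetric space underlying the cover $D$, oriented by the residue of $d\log(u/v)$. By Lemma \ref{lem:rees} and Corollary \ref{cor:gamma},
\begin{equation}\label{eq:move2}
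\gamma_{B_0}(M|_{B_0})=[D_0]+[D_\infty]+\gamma_{B_0}(H(\Lambda)),
\end{equation}
and $[D_0]=[o]$.

Since $G\subset B_0$, we may regard $a_G(H(\Lambda))$ and $a_G(0)$ as oriented $B_0$-algebras. Their underlying spaces are $H(\Lambda)\perp H(\SO_G)$ and $H(\SO_G)$. Corollary \ref{cor:gamma} gives $\gamma_{B_0}(H(\Lambda))=[a_G(H(\Lambda))]-[a_G(0)]$. Putting this together with \eqref{eq:move1} and \eqref{eq:move2}, we obtain
\[
[o]=[a_{B_1}(M|_{B_1})]-[a_{B_1}(0)]-[a_G(H(\Lambda))]+[a_G(0)]-[D_\infty].
\]
The covers on the right map to $B_1$, $G$ or $D_\infty$. The last of these does not meet $D_0$. On $D_0$ the section $v$ is invertible, and the equations of $B_1$ and $G$ restrict to $x_iv^{2m+4}$ and $x_iv^{m+1}$. This proves (b).
\end{proof}

\begin{proposition}\label{prop:finite-covers}
There are a projective space $P$, a coordinate point $o_P\in P$, and covers $(\Gamma^\pm,\nu^\pm)$ with values in $P$, such that $\nu^+$ and $\nu^-$ are finite and
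\[
[o_P]=[\Gamma^+]-[\Gamma^-]\quad\text{in }C(Y,P).
\]
\end{proposition}

\begin{proof}
Multiply the $m+1$ identities of Lemma \ref{lem:cone}. This expresses $[(o,\dots,o)]$ as an integral linear combination of covers
\[
\Gamma_0\times_Y\dots\times_Y\Gamma_m\longrightarrow(\PP^{m+1})^{m+1},
\]
where $\Gamma_i$ satisfies (a), and satisfies (b) for the index $i$. We claim that each of these maps is finite. Let $(w_0,\dots,w_m)$ be a geometric point of the image. The $x_i$ have no common zero on $Y$, so $w_i\neq o$ for some $i$ by (b). By (a), the fiber over this point lies over the single point $\rho(w_i)$ of $Y$, and hence is finite. The map is also proper, which proves the claim.

Compose with the Segre embedding $(\PP^{m+1})^{m+1}\subset P$, which sends $(o,\dots,o)$ to a coordinate point. Collecting the positive and the negative terms gives $\Gamma^+$ and $\Gamma^-$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:moving}}
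Fix $S$ and $i\geq0$, and put
\[
A_N=\pi_i\Sing\G^{\st}(Y_N)^{\gp}(S),\qquad A'_N=\pi_i\Sing\G^{\fin}(Y_N)^{\gp}(S).
\]
We have to show that the maps $\iota:A_N\to A'_N$ induce a bijection on colimits.

Fix $N$, and take $P$ as in Proposition \ref{prop:finite-covers}. Let $s:\PP^N\times P\to\PP^{N'}$ be the Segre embedding. We number the coordinates so that $s(-,o_P)$ is the standard linear embedding.

Let $(\Gamma,\nu)$ be a cover with values in $P$, and let $(Z,f)\in\G^{\fin}(Y_N)$. The scheme $Z\times_{Y_N}\Gamma$ is finite locally free over $Z$. The product of the two orientations makes it an oriented Gorenstein $d$-fold. Put
\[
\Gamma_*(Z,f)=\Big(Z\times_{Y_N}\Gamma,\ \big(s(f_j,\nu)\big)_{0\leq j\leq r}\Big)\in\G(Y_{N'}).
\]
Since $s$ is a closed embedding, we have:
\begin{enumerate}[leftmargin=25pt,label={\rm(\roman*)}]
\item $\Gamma_*(Z,f)$ is finite over $Y_{N'}$;
\item if $(Z,f)$ is strongly finite, so is $\Gamma_*(Z,f)$;
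\item if $\nu$ is finite, then $\Gamma_*(Z,f)$ is strongly finite.
\end{enumerate}
For (iii), note that the composite $Z\times_{Y_N}\Gamma\to\Gamma_S\to P_S$ is already finite.

The operation $\Gamma_*$ is a map of presheaves of commutative monoids, and it is additive in $\Gamma$. A homotopy of covers gives a natural homotopy of operations, for which (i) and (ii) still hold. So every element of $C(Y_N,P)$ induces homomorphisms $A_N\to A_{N'}$ and $A'_N\to A'_{N'}$. The element $[o_P]$ induces the transition maps.

By (iii), we have a homomorphism
\[
\psi=\Gamma^+_*-\Gamma^-_*:A'_N\longrightarrow A_{N'}.
\]
By Proposition \ref{prop:finite-covers}, the composite $\psi\iota$ is the transition map $A_N\to A_{N'}$, and $\iota\psi$ is the transition map $A'_N\to A'_{N'}$. The result follows.\qed

\section{Proof of the main theorem}\label{sec:main}

\begin{theorem}\label{thm:main}
For every $d\geq0$, the map $\sigma_d:\G_d^{\gp}\to\GWs^{[-d]}$ is an $\A^1$-equivalence.
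\end{theorem}

Since $\GWs^{[-d]}$ is $\A^1$-invariant, Theorem \ref{thm:intro-main} follows by evaluating on $\Spec k$. Since every smooth scheme is covered by affine ones, it also follows that $\sigma_d$ is a motivic equivalence over $k$.

\begin{proof}
Put $\mathcal P=\colim_N\G^{\fin}(\PP^N)$. The forgetful map $\mathcal P\to\G_d$ is objectwise essentially surjective, because our schemes are projective. Hence $\G_d$ is the objectwise realization of the \v Cech nerve $\mathcal P_\bullet$ of this map. The term $\mathcal P_r$ classifies oriented Gorenstein $d$-folds with $r+1$ finite maps to $\PP^\infty$, that is,
\[
\mathcal P_r=\colim_N\G^{\st}\big((\PP^N)^{r+1}\big).
\]
The face maps are induced by the projections which omit one factor.

Fix $S$, and put $X_r=\Sing\mathcal P_r^{\gp}(S)$. Group completion and $\Sing$ commute with realization. So $X_\bullet$ is a simplicial connective spectrum with $|X_\bullet|\simeq\Sing\G_d^{\gp}(S)$, and there is a first quadrant spectral sequence
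\[
E^1_{r,i}=\pi_iX_r\ \Longrightarrow\ \pi_{r+i}\Sing\G_d^{\gp}(S).
\]

Fix $i$. For $r\geq-1$, put
\[
F_r=\colim_N\ \pi_i\Sing\F\big((\PP^N)^{r+1}\big)(S).
\]
Thus $F_{-1}=\GW_i^{[-d]}(S)$. Pushforward along the projections defines face maps $\partial_j:F_r\to F_{r-1}$. By Theorems \ref{thm:moving} and \ref{thm:linear}, the maps $\sigma_Y$ induce isomorphisms
\[
\pi_iX_r\xrightarrow{\ \cong\ }F_r\qquad(r\geq0).
\]
They commute with the face maps, because $\sigma_Y$ is compatible with all morphisms in $Y$. For the same reason, the composite $\pi_iX_0\to\pi_i|X_\bullet|\xrightarrow{\sigma_d}F_{-1}$ corresponds to $\partial_0:F_0\to F_{-1}$.

The groups $F_r$ carry one more operator. Let $h:F_r\to F_{r+1}$ be the pushforward along
\[
(\PP^N)^{r+1}\longrightarrow(\PP^N)^{r+2},\qquad y\longmapsto\big((1:0:\dots:0),y\big).
\]
Then $\partial_0h=\mathrm{id}$ and $\partial_{j+1}h=h\partial_j$, since these identities hold for the morphisms of schemes. Hence the complex
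\[
\cdots\longrightarrow F_1\longrightarrow F_0\longrightarrow F_{-1}\longrightarrow0,
\]
with differential $\sum_j(-1)^j\partial_j$, is exact. So $E^2_{r,i}=0$ for $r>0$, and $\partial_0$ identifies $E^2_{0,i}$ with $\GW_i^{[-d]}(S)$. The spectral sequence collapses, and $\sigma_d$ is an isomorphism on $\pi_i$.
\end{proof}

\section{Deformation classes over a field}\label{sec:field}

Let $F$ be a field of characteristic different from two, and let $d\geq1$. We apply Section \ref{sec:geometry} with $B=\PP^d_F$, so that $\E(B)$ is the category of vector bundles. We regard an oriented $B$-algebra as an oriented Gorenstein $d$-fold over $F$, and $\sim$ now denotes deformation equivalence.

\begin{lemma}\label{lem:large}
Let $Z$ be a non-empty oriented Gorenstein $d$-fold over $F$, and let $m\geq0$. Then there is a symmetric $B$-space $E'$ such that
\[
Z\sim a\big(H(\SO(-1)^{m})\perp E'\big).
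\]
\end{lemma}

\begin{proof}
By Noether normalization there is a finite surjective map $Z\to B$. It is flat, because $Z$ is Cohen--Macaulay of pure dimension $d$. So $\SO_Z$ is an oriented $B$-algebra whose unit spans a subbundle. We have $\tau(1)\in H^0(B,\omega_B)=0$. By Lemma \ref{lem:isotropic}, $Z\sim a(E)$ for some $E$.

Let $\varphi:B\to B$ raise the coordinates to the $q$-th power. The bundle $\varphi_*\SO$ is a sum of line bundles, with one summand $\SO(-j)$ for each monomial of degree $jq$ whose exponents are all less than $q$. So $\varphi_*\SO/\SO$ has $\binom{q+d}{d}-d-1$ summands $\SO(-1)$. Since $d\geq1$, this number is at least $m$ for large $q$.

The oriented $B$-algebra $\varphi_*a(E)$ defines the same oriented scheme as $a(E)$. Its underlying space is $H(\varphi_*\SO)\perp\varphi_*E$, and its unit spans the summand $\SO$ of $\varphi_*\SO$. Applying Lemma \ref{lem:isotropic} again gives
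\[
Z\sim a\big(H(\varphi_*\SO/\SO)\perp\varphi_*E\big),
\]
which has the required form.
\end{proof}

\begin{proposition}\label{prop:divide}
Let $Z$ and $W$ be non-empty oriented Gorenstein $d$-folds over $F$. Then $Z\sim W\sqcup Z'$ for some non-empty $Z'$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:large}, $W\sim a(E)$ for some $E$. Put $V=E\oplus\SO$. Choose a surjection $\SO(-e)^b\to V$ with $e\geq1$. The monomials of degree $e-1$ embed $\SO(-e)$ as a subbundle of a sum of copies of $\SO(-1)$. Hence, for some $m$, the bundle $\SO(-1)^m$ has a filtration by subbundles with $V$ as one of its graded pieces. By Lemma \ref{lem:rees}, it is homotopic to $V\oplus V'$ for some vector bundle $V'$.

Since two is invertible, $H(V)\cong E\perp(-E)\perp H(\SO)$. Lemma \ref{lem:large} for this $m$ therefore gives
\[
Z\sim a\big(E\perp H(\SO)\perp E''\big)
\]
for some $E''$.

On the other hand, the algebra $a(E)\times a(E'')$ has underlying space $E\perp E''\perp H(\SO\oplus\SO)$. Its unit spans the diagonal $L$ of the Lagrangian $\SO\oplus\SO$, so $L^\perp/L\cong E\perp E''\perp H(\SO)$. By Lemma \ref{lem:isotropic}, $Z\sim a(E)\times a(E'')$. Take $Z'=\Spec_Ba(E'')$.
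\end{proof}

\begin{theorem}\label{thm:field}
The map $\sigma_d$ is a bijection from the set of deformation classes of non-empty oriented Gorenstein $d$-folds over $F$ to $\GW_0^{[-d]}(F)$. The invariants listed in Theorem \ref{thm:intro-field} are complete.
\end{theorem}

\begin{proof}
The non-empty deformation classes form a non-empty commutative semigroup $\Sigma$. By Proposition \ref{prop:divide}, every equation $w+x=z$ is solvable in $\Sigma$. Hence $\Sigma$ is a group. The image of a flat proper morphism is open and closed, so the empty scheme forms a class by itself. Thus the monoid $\pi_0\Sing\G_d(\Spec F)$ is $\Sigma\sqcup\{\emptyset\}$, and its group completion is $\Sigma$. The first claim follows from Theorem \ref{thm:main} with $k=F$.

For $d\equiv0,1,2,3\pmod4$, the group $\GW_0^{[-d]}(F)$ is $\GW(F)$, $\Z/2$, $\Z$, $0$, respectively, cf.\ \cite{Wal}. The second and the third group are generated by the hyperbolic class $H(F)$. Over a field, a complex with a form is isometric to its cohomology. Hence
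\[
\sigma_d(Z)=[H^{d/2}(Z,\SO_Z)]+\sum_{i<d/2}(-1)^ih^i(Z,\SO_Z)\cdot H(F),
\]
where the first term is absent for odd $d$. This gives (b) and (d) of Theorem \ref{thm:intro-field}. For even $d$, the rank of this class is $\chi(Z,\SO_Z)$. An element of $\GW(F)$ is determined by its rank and its Witt class, and an element of $\GW_0^{[2]}(F)$ is determined by its rank. This gives (a) and (c).
\end{proof}

We do not know whether, for $d\geq1$, the group completion can also be removed from Theorem \ref{thm:intro-main} on higher homotopy groups.

\appendix

\section{On exact sequences up to homotopy}\label{sec:appendix}

We show that the exact structure of $\E(Y_S)$ is invisible up to $\A^1$-homotopy. In algebraic $K$-theory, the comparison of exact and direct sum $K$-theory by such deformations is due to Grayson \cite{Gra}.

\begin{proposition}\label{prop:split}
Let $Y$ be a product of projective spaces of relative dimension at least $d$. Then the map $\Q(Y)^{\gp}\to\GWs(\E(Y_{-}))$ is an $\A^1$-equivalence.
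\end{proposition}

\begin{proof}
Write $\E$ for the presheaf of exact categories $S\mapsto\E(Y_S)$. Write $\E^\oplus$ for the same categories with the split exact structure. Since two is invertible, $\Q(Y)^{\gp}\simeq\GWs(\E^\oplus)$ by \cite[Theorem A.1]{Sch17}. So it suffices to show that $\GWs(\E^\oplus)\to\GWs(\E)$ is an $\A^1$-equivalence.

Recall from \cite[\S2]{Sch10} that, for an exact category with duality $\mathcal C$, there is a fiber sequence
\begin{equation}\label{eq:fiber}
\GWs(\mathcal C)\longrightarrow|R_\bullet\mathcal C|\longrightarrow|S_\bullet\mathcal C|.
\end{equation}
Here $S_m\mathcal C$ is the groupoid of flags of length $m$ with admissible inclusions. The groupoid $R_m\mathcal C$ consists of symmetric spaces $E$ with an admissible flag of sublagrangians $L_1\subset\dots\subset L_m$.

Let $\mathcal C$ be either $\E$ or $\E^\oplus$, and let $i\E$ denote the underlying groupoid. Passing to graded pieces gives maps of presheaves
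\[
S_m\mathcal C\longrightarrow(i\E)^m,\qquad R_m\mathcal C\longrightarrow(i\E)^m\times\Q(Y),
\]
where the last component is $L_m^\perp/L_m$. These maps have sections, given by direct sums and by hyperbolic spaces. By Lemma \ref{lem:rees}, the opposite composites are naturally homotopic to the identity. In the second case we apply that lemma to the self-dual filtration
\[
L_1\subset\dots\subset L_m\subset L_m^\perp\subset\dots\subset L_1^\perp\subset E.
\]
The Rees construction of a split flag is split, so the argument applies to both exact structures. The targets do not depend on the exact structure. Therefore $S_m\E^\oplus\to S_m\E$ and $R_m\E^\oplus\to R_m\E$ are $\A^1$-equivalences for every $m$, and so are the maps on realizations.

Finally, the base of \eqref{eq:fiber} is connected on every scheme. The realization of a simplicial fiber sequence with levelwise connected base is a fiber sequence. Hence $\Sing$ preserves \eqref{eq:fiber} for both exact structures. The result follows.
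\end{proof}

\begin{thebibliography}{HJNY22}

\bibitem[BM24]{BM} P.~Bangere and J.~Mukherjee, \emph{Extendability of projective varieties via degeneration to ribbons with applications to Calabi--Yau threefolds}, arXiv:2409.03960.

\bibitem[BE95]{BE} D.~Bayer and D.~Eisenbud, \emph{Ribbons and their canonical embeddings}, Trans. Amer. Math. Soc. \textbf{347} (1995).

\bibitem[BH93]{BH} W.~Bruns and J.~Herzog, \emph{Cohen--Macaulay rings}, Cambridge University Press, 1993.

\bibitem[CDH$^+$I]{CDH1} B.~Calm\`es, E.~Dotto, Y.~Harpaz, F.~Hebestreit, M.~Land, K.~Moi, D.~Nardin, T.~Nikolaus and W.~Steimle, \emph{Hermitian $K$-theory for stable $\infty$-categories I: Foundations}, arXiv:2009.07223.

\bibitem[CDH$^+$II]{CDH2} The same authors, \emph{Hermitian $K$-theory for stable $\infty$-categories II: Cobordism categories and additivity}, arXiv:2009.07224.

\bibitem[CHN24]{CHN} B.~Calm\`es, Y.~Harpaz and D.~Nardin, \emph{A motivic spectrum representing hermitian $K$-theory}, arXiv:2402.15136.

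\bibitem[Con00]{Con} B.~Conrad, \emph{Grothendieck duality and base change}, Lecture Notes in Math. 1750, Springer, 2000.

\bibitem[FL98]{FL} E.~Friedlander and H.~B.~Lawson, \emph{Moving algebraic cycles of bounded degree}, Invent. Math. \textbf{132} (1998).

\bibitem[GLL15]{GLL} O.~Gabber, Q.~Liu and D.~Lorenzini, \emph{Hypersurfaces in projective schemes and a moving lemma}, Duke Math. J. \textbf{164} (2015).

\bibitem[Gra95]{Gra} D.~Grayson, \emph{Weight filtrations via commuting automorphisms}, $K$-Theory \textbf{9} (1995).

\bibitem[HJNY22]{HJNY} M.~Hoyois, J.~Jelisiejew, D.~Nardin and M.~Yakerson, \emph{Hermitian $K$-theory via oriented Gorenstein algebras}, J. Reine Angew. Math. \textbf{793} (2022).

\bibitem[HX25]{HX} T.~Huang and H.~Xie, \emph{Hermitian $K$-theory of Lagrangian Grassmannians via reducible Gorenstein models}, arXiv:2508.07166.

\bibitem[Kel99]{Kel} B.~Keller, \emph{On the cyclic homology of exact categories}, J. Pure Appl. Algebra \textbf{136} (1999).

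\bibitem[Law89]{Law} H.~B.~Lawson, \emph{Algebraic cycles and homotopy theory}, Ann. of Math. \textbf{129} (1989).

\bibitem[MW07]{MW} I.~Madsen and M.~Weiss, \emph{The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. \textbf{165} (2007).

\bibitem[MS24]{MS} D.~Marlowe and M.~Schlichting, \emph{Higher $K$-theory of forms III: from chain complexes to derived categories}, arXiv:2411.09401.

\bibitem[McS76]{McS} D.~McDuff and G.~Segal, \emph{Homology fibrations and the ``group-completion'' theorem}, Invent. Math. \textbf{31} (1976).

\bibitem[MV99]{MV} F.~Morel and V.~Voevodsky, \emph{$\A^1$-homotopy theory of schemes}, Publ. Math. IH\'ES \textbf{90} (1999).

\bibitem[Mum71]{Mum} D.~Mumford, \emph{Theta characteristics of an algebraic curve}, Ann. Sci. \'Ecole Norm. Sup. \textbf{4} (1971).

\bibitem[Rei87]{Rei} M.~Reid, \emph{The moduli space of $3$-folds with $K=0$ may nevertheless be irreducible}, Math. Ann. \textbf{278} (1987).

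\bibitem[Sch10]{Sch10} M.~Schlichting, \emph{The Mayer--Vietoris principle for Grothendieck--Witt groups of schemes}, Invent. Math. \textbf{179} (2010).

\bibitem[Sch17]{Sch17} M.~Schlichting, \emph{Hermitian $K$-theory, derived equivalences and Karoubi's fundamental theorem}, J. Pure Appl. Algebra \textbf{221} (2017).

\bibitem[ST15]{ST} M.~Schlichting and G.~S.~Tripathi, \emph{Geometric models for higher Grothendieck--Witt groups in $\A^1$-homotopy theory}, Math. Ann. \textbf{362} (2015).

\bibitem[Wal03]{Wal} C.~Walter, \emph{Grothendieck--Witt groups of triangulated categories}, preprint, 2003.

\end{thebibliography}

\end{document}
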